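\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\U{\mathbf U}
\def\V{\mathbf V}
\def\W{\mathbf W}
\def\F{\mathbf F}
\def\M{\mathcal M}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\E{\mathbb E}
\def\tp{^{\rm t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title{Isometry and complete isomorphism for $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cB$ be a $C^*$-algebra of operators and let $\cB\tp$ be the algebra of their transposes, a copy of the opposite algebra of $\cB$. The two are isometric, and it is known that they need not be $*$-isomorphic. This leaves the question of whether they are always isomorphic as operator spaces. We show that they are not. There is a simple separable unital $C^*$-algebra $\cB$, with a unique tracial state, such that no completely bounded map takes a closed subspace of $\cB\otimes\cC$, with $\cC$ exact, onto $\cB\tp$. We also obtain a purely infinite example, and a continuum of isometric $C^*$-algebras no two of which are completely isomorphic.
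\end{abstract}
\maketitle

\section{Introduction}

In 1951 Kadison \cite{Ka} proved that a linear isometry of one unital $C^*$-algebra onto another is a Jordan $*$-isomorphism followed by multiplication by a unitary. The norm therefore remembers the symmetrized product, but it may forget the order of the factors. The basic example is transposition, which carries a $C^*$-algebra $\cB$ isometrically onto a copy $\cB\tp$ of its opposite.

The order of the factors is recorded by the matrix norms: $C^*$-algebras are completely isometric exactly when they are $*$-isomorphic. Connes \cite{Co} found a factor which is not $*$-isomorphic to its opposite. Phillips \cite{Ph} derived a simple separable example, and Phillips and Viola \cite{PV} an exact one. Farah and Hirshberg \cite{FH} constructed non-separable simple nuclear examples from Jensen's diamond principle. Each of these results rules out a complete isometry between $\cB$ and $\cB\tp$.

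Complete isomorphism, that is, the existence of a completely bounded bijection with completely bounded inverse, is a much coarser relation. All separable nuclear $C^*$-algebras which are not of type I fall into a single class (cf. \cite{Ki}), and so do all infinite dimensional injective factors with separable predual (cf. \cite{CS}). The relation is nevertheless finer than isomorphism of Banach spaces. Pisier \cite{P3} showed that the free group factors are isomorphic to $B(\ell_2)$ as Banach spaces, although they are not injective and hence not completely isomorphic to it. However, the usual invariants, such as injectivity, exactness and the approximation properties, are shared by an algebra and its opposite. This leads to the question: \emph{is every $C^*$-algebra completely isomorphic to its opposite? More generally, are isometric $C^*$-algebras completely isomorphic?} We know of no earlier answer to either form of the question.

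Our starting point is a device of Misra, Pal and Varughese \cite[Section 5]{MPV}. A tuple of matrices $\mathbf A=(A_1,\ldots,A_n)$ and its transpose $\mathbf A\tp$ define the same norm on $\mathbb C^n$. For many pairs of $2\times2$ matrices, these authors separate the two operator space structures by evaluating the defining functions $\sum z_lA_l$ and $\sum z_lA_l\tp$ at one well chosen tuple of test matrices. Their conclusion concerns the identity map. To exclude every map, we choose test matrices which separate $\mathbf A\tp$ from \emph{all the tuples in the $C^*$-algebra generated by $\mathbf A$}.

We show that the answer to the question is negative. There is a simple separable unital $C^*$-algebra $\cB$ with a unique tracial state such that, for every exact $\cC$, the algebra $\cB\tp$ is not completely isomorphic to a subspace of $\cB\otimes\cC$, or even to a quotient of a subspace (Theorem \ref{main}). The obstruction is carried by $n$-dimensional subspaces and has size $\sqrt n$, the largest order possible. In particular, $\cB\otimes\mathcal O_2$ is a separable purely infinite simple $C^*$-algebra which is not $*$-isomorphic to its opposite. The arguments of \cite{Ph,PV} go through the factor generated in a tracial representation, and do not apply to such algebras. Finally, one separable Banach space carries a continuum of $C^*$-algebra structures, with the same norm, which are pairwise not completely isomorphic (Theorem \ref{continuum}).

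The closest earlier work is that of Junge and Pisier \cite{JP}, who proved that the operator spaces of a given dimension $n\geq3$ form a non-separable family. From them we take the use of a sequence of unitary tuples which have large tensor norm against their own conjugates and small tensor norm against one another. The new ingredient is Theorem \ref{key}. It bounds $\sum F_l(\U)\otimes U_l$, where the $F_l$ are arbitrary polynomials in the \emph{same} random unitaries that appear in the second factor. Independent factors are treated in \cite{HT,BeC,BC2}, and polynomials in the matrices $U_l\otimes U_l$ in \cite{BC1}; these results do not cover our situation. Our proof uses integration by parts on the unitary group, as Hastings \cite{Ha} did for quantum expanders, and is otherwise elementary.

\section{Preliminaries}

Operator spaces are assumed to be complete, and $\otimes$ is the minimal tensor product. We write $\M_N$ for the $N\times N$ matrices, $e_{ij}$ for the matrix units, $\Tr$ for the trace and $\tr$ for the normalized trace. If $X\subseteq B(\mathcal H)$, then $X\tp=\{x\tp:x\in X\}$, the transpose being taken in a fixed orthonormal basis. For a $C^*$-algebra this is a copy of the opposite algebra. The completely bounded norm of a map is unchanged when its domain and range are both transposed.

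We need two facts about exactness (see \cite[Chapter 17]{P2}). First, nuclear $C^*$-algebras and the reduced $C^*$-algebras of free groups are exact, as are matrix algebras over them. Second, if $\cC$ is exact, $E\subseteq\cC$ is finite dimensional and $\varepsilon>0$, then there is an injective linear map
\begin{equation}\label{exact}
\phi:E\to\M_s\quad\text{with}\quad\|\phi\|_{cb}\leq1,\qquad\|\phi^{-1}|_{\phi(E)}\|_{cb}\leq1+\varepsilon .
\end{equation}

\subsection{Polynomials in unitaries}
Let $G$ be the free group on $g_1,g_2,\ldots$, and let $\lambda$ be its left regular representation. A \emph{polynomial} is a finite sum $F=\sum_w\gamma_w\otimes w$ with $w\in G$ and $\gamma_w\in\M_r$. For a sequence of unitaries $\U=(U_1,U_2,\ldots)$, put $F(\U)=\sum_w\gamma_w\otimes w(\U)$. We write $\lambda$ also for the sequence $(\lambda(g_l))$, and $\overline{\U}$ for the sequence of entrywise conjugates. We call $F$ \emph{contractive} if its norm in $\M_r\otimes C^*(G)$ is at most $1$. In that case $\|F(\U)\|\leq1$ for every $\U$, and $\|\gamma_w\|\leq1$ for every $w$.

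The following inequality is well known (cf. \cite{HP}).

\begin{lem}\label{free}
If $y_1,\ldots,y_n$ are contractions, then $\|\sum_{l=1}^ny_l\otimes\lambda(g_l)\|\leq2\sqrt n$.
\end{lem}

\begin{proof}
Let $p_l$ and $p_l'$ be the projections of $\ell_2(G)$ onto the spans of the reduced words beginning with $g_l$ and with $g_l^{-1}$, respectively. Then $\lambda(g_l)=p_l\lambda(g_l)+\lambda(g_l)p_l'$. The contractions $y_l\otimes p_l\lambda(g_l)$ have orthogonal ranges, and so do the adjoints of the contractions $y_l\otimes\lambda(g_l)p_l'$. Each of the two sums thus has norm at most $\sqrt n$.
\end{proof}

\subsection{Strong convergence}
Let $\W^m$, $m\geq1$, be sequences of unitary matrices, all the terms of $\W^m$ having the same size. We say that $\W^m$ \emph{converges strongly} if $\|f(\W^m)\|\to\|f(\lambda)\|$ for every $f\in\mathbb C[G]$. Since $\lambda$ is given by real matrices, $\overline{\W}{}^m$ then converges strongly too.

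A \emph{Haar sequence of size $N$} is a sequence $\U$ of independent Haar distributed unitaries in $\M_N$. Collins and Male \cite{CM} proved that for such sequences, and each $f\in\mathbb C[G]$,
\begin{equation}\label{cm}
\|f(\U)\|\longrightarrow\|f(\lambda)\|\quad\text{in probability as }N\to\infty .
\end{equation}

\begin{lem}\label{strong}
If $\W^m$ converges strongly and finitely many $\gamma_w$ are given in an exact $C^*$-algebra, then
$$\limsup_m\Big\|\sum_w\gamma_w\otimes w(\W^m)\Big\|\leq\Big\|\sum_w\gamma_w\otimes\lambda(w)\Big\|.$$
\end{lem}

\begin{proof}
The assignment $\lambda(w)\mapsto(w(\W^m))_m$ extends to a $*$-homomorphism of $C^*_\lambda(G)$ into the algebra of bounded sequences of matrices modulo null sequences. It is completely contractive, which proves the lemma when the $\gamma_w$ are matrices. For the general case apply \eqref{exact} to the span of the $\gamma_w$.
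\end{proof}

\subsection{Integration by parts}
Let $\U$ be a Haar sequence of size $N$ and fix an index $l$. For a skew-adjoint $H\in\M_N$, let $D_H$ be the derivative at $t=0$ along $U_l\mapsto e^{tH}U_l$, the other unitaries being held fixed. Extend $H\mapsto D_H$ complex linearly to $\M_N$, and put $D_{ij}=D_{e_{ij}}$. Each $D_{ij}$ obeys the Leibniz rule, and
\begin{equation}\label{ibp}
D_{ij}U_l=e_{ij}U_l,\qquad D_{ij}U_l^*=-U_l^*e_{ij},\qquad\E\,D_{ij}\varphi=0 .
\end{equation}
The last identity holds for every smooth function $\varphi$ of finitely many of the unitaries, by invariance of Haar measure.

We also use concentration of measure \cite[Corollary 17]{MM}. There is an absolute constant $c_0>0$ with the following property. If $\varphi$ is a complex function on a finite power of $U(N)$ which is $\ell$-Lipschitz for the $\ell_2$-sum of the Hilbert--Schmidt metrics, then $\Prob(|\varphi-\E\varphi|\geq t)\leq4\exp(-c_0Nt^2/\ell^2)$ for all $t>0$. For a word $w$ of length at most $L$, the function $\tr w(\U)$ is $L/\sqrt N$-Lipschitz. Hence, with another absolute constant $c_1$,
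\begin{equation}\label{conc}
\begin{gathered}
\Prob\big(|\tr w(\U)-\E\tr w(\U)|\geq t\big)\leq4e^{-c_0N^2t^2/L^2},\\
\operatorname{Var}\tr w(\U)\leq(c_1L/N)^2 .
\end{gathered}
\end{equation}

\begin{lem}\label{words}
If $w\neq e$ has length at most $L$ and $4c_1L^2\leq N$, then $(\E|\tr w(\U)|^2)^{1/2}\leq2c_1L/N$.
\end{lem}

\begin{proof}
Put $\sigma=2c_1L/N$ and argue by induction on the length of $w$. Conjugating and inverting if necessary, we may assume that $w$ is cyclically reduced and begins with a generator $g_l$. By \eqref{ibp}, $\sum_{i,j}\E D_{ij}\Tr(e_{ji}w(\U))=0$. We expand this using $\sum_{i,j}\Tr(e_{ji}Ae_{ij}B)=\Tr A\,\Tr B$.

The first letter contributes $N\Tr w(\U)$. Every other occurrence of $g_l^{\pm1}$ contributes $\pm\Tr w_1(\U)\Tr w_2(\U)$, where $w=w_1w_2$ is cut just before that $g_l$ or just after that $g_l^{-1}$. Both pieces are non-empty, because $w$ does not end with $g_l^{-1}$. The induction hypothesis and the Cauchy--Schwarz inequality give $|\E\tr w(\U)|\leq L\sigma^2\leq\sigma/2$. By \eqref{conc} the standard deviation is also at most $\sigma/2$.
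\end{proof}

\section{Defining Tuples and Test Matrices}\label{tests}

For each $k\geq1$ let $\U^k=(U_1^k,U_2^k,\ldots)$ be a sequence of unitaries in $\M_{N_k}$. These are our test matrices. They are arbitrary in this section and will be chosen in Section \ref{choice}. For an infinite set $\Lambda\subseteq\mathbb N$, put
$$u_l=\bigoplus_{k\in\Lambda}U_l^k,\qquad\cA_\Lambda=C^*(u_1,u_2,\ldots)\subseteq\prod_{k\in\Lambda}\M_{N_k}.$$
The defining tuple is $\mathbf A=(u_1^*,\ldots,u_n^*)$. Its transpose is $\mathbf A\tp=(\overline u_1,\ldots,\overline u_n)$, and the $\overline u_l$, $l\geq1$, generate $\cA_\Lambda\tp$.

\begin{ex}(The transposed tuple)
The vector $\sum_ie_i\otimes e_i$ is fixed by $\overline U\otimes U$ for every unitary matrix $U$. So the defining function of $\mathbf A\tp$ takes the largest possible value at the test matrices:
\begin{equation}\label{large}
\Big\|\sum_{l=1}^n\overline u_l\otimes U_l^k\Big\|=n,\qquad k\in\Lambda .
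\end{equation}
\end{ex}

We compare this with the following property.

\begin{defn}
An operator space $X$ is \emph{tame along $\Lambda$} if, for all $n,r\geq1$ and all $y_1,\ldots,y_n\in\M_r(X)$,
$$\limsup_{k\in\Lambda}\Big\|\sum_{l=1}^ny_l\otimes U_l^k\Big\|\leq9\sqrt n\,\max_l\|y_l\|.$$
\end{defn}

\noindent{\bf Note:} Replacing $y_l$ by $y_l'$ changes the left side by at most $\sum_l\|y_l-y_l'\|$. It is therefore enough to check the inequality on a dense set of tuples.

\begin{lem}\label{perm}
Tameness along $\Lambda$ passes to
\begin{enumerate}
\item[(i)] subspaces, closures of increasing unions, and $c_0$-direct sums;
\item[(ii)] tensor products with exact $C^*$-algebras.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of (i)]
Subspaces and finite direct sums are immediate from the definition. The other cases follow from the Note.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $X$ be tame and $\cC$ exact. By the Note we may take $y_l\in\M_r(X)\otimes E$, with $E\subseteq\cC$ finite dimensional. Let $\phi$ be as in \eqref{exact}, and put $y_l'=({\rm id}\otimes\phi)(y_l)\in\M_{rs}(X)$. Then $\|y_l'\|\leq\|y_l\|$, and $\|\sum y_l\otimes U_l^k\|\leq(1+\varepsilon)\|\sum y_l'\otimes U_l^k\|$ for every $k$. Use the tameness of $X$ and let $\varepsilon\to0$.
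\end{proof}

\begin{prop}\label{obstruct}
Let $X$ be tame along $\Lambda$, let $Y$ be an operator space containing $\cA_\Lambda\tp$ completely isometrically, and let $q:X\to Y$ be completely bounded.
\begin{enumerate}
\item[(i)] If $q(y_l)=\overline u_l$ for $1\leq l\leq n$, then $\|q\|_{cb}\max_l\|y_l\|\geq\sqrt n/9$.
\item[(ii)] The map $q$ is not surjective.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{large}, $n\leq\|q\|_{cb}\|\sum_ly_l\otimes U_l^k\|$ for every $k\in\Lambda$. Letting $k\to\infty$ gives (i). If $q$ were surjective, the open mapping theorem would provide a bounded sequence $(y_l)$ with $q(y_l)=\overline u_l$ for all $l$. This contradicts (i) for large $n$.
\end{proof}

It remains to find test matrices for which $\cA_\Lambda$ itself is tame.

\section{Haar Unitaries Tested against Their Own Polynomials}

\begin{thm}\label{key}
Let $F_1,\ldots,F_n$ be contractive polynomials with coefficients in $\M_r$, and let $\U$ be a Haar sequence of size $N$. Then
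$$\lim_{N\to\infty}\Prob\Big(\Big\|\sum_{l=1}^nF_l(\U)\otimes U_l\Big\|>9\sqrt n\Big)=0 .$$
\end{thm}

It is essential that the constant depends neither on $r$ nor on the degrees of the $F_l$. Throughout this section the polynomials are fixed, and $o(1)$ refers to $N\to\infty$.

We work on $(\mathbb C^{2r}\otimes\mathbb C^N)\otimes\mathbb C^N$. Put
$$y_l=\begin{pmatrix}0&F_l(\U)\\0&0\end{pmatrix},\qquad T=\sum_{l=1}^n\big(y_l\otimes U_l+y_l^*\otimes U_l^*\big).$$
Then $T$ is self-adjoint, and its norm is the one in the theorem. Call an operator \emph{elementary} if it has the form $z'\otimes z''$, with contractions $z'\in\M_{2r}\otimes\M_N$ and $z''\in\M_N$. Thus $T^k$ is a sum of $(2n)^k$ elementary operators, and $\|T\|\leq2n$.

Let $e_{ij}^{(1)}$ and $e_{ij}^{(2)}$ be the matrix units acting on the first and on the second copy of $\mathbb C^N$. We use the flip $\Sigma$, which is unitary, and the normalized partial trace $\Gamma$ over the second copy:
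$$\Sigma=\sum_{i,j}e_{ij}^{(1)}e_{ji}^{(2)},\qquad\Gamma(Z)=\frac1N\sum_{i,j}e_{ij}^{(2)}Ze_{ji}^{(2)}.$$
Note that $\Gamma(z'\otimes z'')=\tr(z'')\,z'\otimes I$. Finally, set
$$a=4\sqrt n,\qquad h=\big\lceil\sqrt{\log N}\,\big\rceil,\qquad p=\big\lceil(\log N)^2\big\rceil .$$
Let $Q$ be the spectral projection of $|T|$ for $(a,\infty)$, and let $\delta=\|\Gamma(Q)\|\leq1$. The proof has three steps.

\medskip
{\bf Step 1:} The large eigenvalues of $T$ carry little weight in the partial trace.

\begin{lem}\label{small}
For large $N$ we have $\Prob(\delta>2\cdot4^{-h})\leq e^{-\sqrt N}$.
\end{lem}

\begin{proof}
There are at most $(2n+1)^{2h}$ words of length at most $2h$ in $g_1,\ldots,g_n$. For large $N$, Lemma \ref{words} gives $|\E\tr w(\U)|\leq\frac12N^{-1/2}$ for each non-trivial one. By \eqref{conc}, all the non-trivial ones satisfy $|\tr w(\U)|\leq N^{-1/2}$ outside an event of probability at most
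$$4(2n+1)^{2h}\exp\big(-c_0N/(16h^2)\big)\leq e^{-\sqrt N}.$$

Fix $\U$ outside this event. Expand $T^{2h}$ as a sum of $(2n)^{2h}$ terms $z'\otimes w(\U)$, where $z'$ is a product of the $y_l$ and $y_l^*$. The coefficients $z'$ of the terms with $w=e$ in $G$ add up to $({\rm id}\otimes\tau)(T_\infty^{2h})$. Here $\tau$ is the canonical trace on $C^*_\lambda(G)$ and
$$T_\infty=\sum_{l=1}^n\big(y_l\otimes\lambda(g_l)+y_l^*\otimes\lambda(g_l)^*\big).$$
By Lemma \ref{free}, $\|T_\infty\|=\|\sum F_l(\U)\otimes\lambda(g_l)\|\leq2\sqrt n$. Therefore
$$\|\Gamma(T^{2h})\|\leq(2\sqrt n)^{2h}+(2n)^{2h}N^{-1/2}.$$
Since $0\leq Q\leq a^{-2h}T^{2h}$, we get $\delta\leq4^{-h}(1+n^hN^{-1/2})$. This is at most $2\cdot4^{-h}$ for large $N$.
\end{proof}

{\bf Step 2:} Two deterministic estimates for the terms which integration by parts will produce.

Fix $l\leq n$ and put $d=y_l\otimes U_l$. For elementary operators $b,c$, for $s\in\{1,2\}$, and for non-negative integers $k,k'$ with $k+k'=2p-2$, define
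$$J_s(k)=\frac1N\sum_{i,j}\tr\big(e_{ji}^{(2)}d\,T^k\,b\,e_{ij}^{(s)}c\,T^{k'}\big).$$

\begin{lem}\label{terms}
With this notation,
\begin{enumerate}
\item[(i)] $|J_s(k)|\leq a^k\tr|T|^{k'}+a^{k'}\tr|T|^k+2\sqrt\delta\,\tr T^{2p-2}$ for $s=1,2$;
\item[(ii)] $|J_1(k)|\leq N^{-1}\min\big\{(2n)^k\tr|T|^{k'},\ (2n)^{k'}\tr|T|^k\big\}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of (i)]
Let $(\xi_\alpha)$ be an orthonormal basis with $T\xi_\alpha=t_\alpha\xi_\alpha$, and let $O=\{\alpha:|t_\alpha|>a\}$. Write $A_{ij}=e_{ji}^{(2)}d$ and $B_{ij}=be_{ij}^{(s)}c$, and put
$$\mu_{\alpha\beta}=\frac1N\sum_{i,j}|\langle A_{ij}\xi_\alpha,\xi_\beta\rangle|^2,\qquad\nu_{\alpha\beta}=\frac1N\sum_{i,j}|\langle B_{ij}\xi_\beta,\xi_\alpha\rangle|^2.$$
The operators $b,c,d$ are contractions and $\sum_{i,j}e_{ij}e_{ji}=NI$. Hence every row sum and every column sum of $\mu$ and of $\nu$ is at most $1$. Moreover,
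$$\sum_{\beta\in O}\mu_{\alpha\beta}=\langle d^*\Gamma(Q)d\,\xi_\alpha,\xi_\alpha\rangle\leq\delta,\qquad\sum_{\alpha\in O}\mu_{\alpha\beta}=\langle\Gamma(dQd^*)\xi_\beta,\xi_\beta\rangle\leq\delta,$$
where the second bound uses $\Gamma(dQd^*)=(y_l\otimes I)\Gamma(Q)(y_l^*\otimes I)$.

Let $\omega_{\alpha\beta}=(\mu_{\alpha\beta}\nu_{\alpha\beta})^{1/2}$. By the Cauchy--Schwarz inequality the row and column sums of $\omega$ are at most $1$, and those of its restriction to $O\times O$ are at most $\sqrt\delta$. Computing the trace in the basis $(\xi_\alpha)$ and using the same inequality in $(i,j)$, we find
$$\Big|\frac1N\sum_{i,j}\Tr(A_{ij}T^kB_{ij}T^{k'})\Big|\leq\sum_{\alpha,\beta}|t_\alpha|^k|t_\beta|^{k'}\omega_{\alpha\beta}.$$
The pairs with $\alpha\notin O$ contribute at most $a^k\Tr|T|^{k'}$, and those with $\beta\notin O$ at most $a^{k'}\Tr|T|^k$. On $O\times O$ we use $|t_\alpha|^k|t_\beta|^{k'}\leq t_\alpha^{2p-2}+t_\beta^{2p-2}$, which gives at most $2\sqrt\delta\,\Tr T^{2p-2}$. Dividing by the dimension proves (i).
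\end{proof}

\begin{proof}[Proof of (ii)]
For an elementary operator $z'\otimes z''$, the two operators
\begin{align*}
\sum_{i,j}e_{ji}^{(2)}(z'\otimes z'')e_{ij}^{(1)}&=(z'\otimes I)\,\Sigma\,(I\otimes z''),\\
\sum_{i,j}e_{ij}^{(1)}(z'\otimes z'')e_{ji}^{(2)}&=(I\otimes z'')\,\Sigma\,(z'\otimes I)
\end{align*}
are contractions. Applying the first identity to the $(2n)^k$ elementary summands of $dT^kb$ gives the first bound. For the other, permute the factors cyclically under the trace and apply the second identity to the summands of $cT^{k'}$.
\end{proof}

{\bf Step 3:} An inequality for the moment of order $2p$.

\begin{proof}[Proof of Theorem \ref{key}]
Let $x=(\E\tr T^{2p})^{1/2p}$. Then $x\leq2n$, and by H\"older's inequality $\E\tr|T|^k\leq x^k$ for $0\leq k\leq2p$. We claim that $x<2a$ for all large $N$. Suppose that $x\geq2a$; in particular $x\geq1$.

Fix $l\leq n$ and let $D_{ij}$ differentiate in $U_l$. By \eqref{ibp}, applying $D_{ij}$ to a word gives one term $\pm w'(\U)e_{ij}w''(\U)$ for each occurrence of $g_l^{\pm1}$. Hence there is a number $K$, depending only on the polynomials, such that
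$$D_{ij}d=e_{ij}^{(2)}d+R_{ij},\qquad D_{ij}T=e_{ij}^{(2)}d-d^*e_{ij}^{(2)}+R_{ij}',$$
where each of $R_{ij}$ and $R_{ij}'$ is a sum of at most $K$ terms $be_{ij}^{(1)}c$, with elementary $b,c$ that do not depend on $i,j$. These terms come from differentiating the coefficients $y_m$ and $y_m^*$. In $R_{ij}=(D_{ij}y_l)\otimes U_l$ we may take each $b$ to be of the form $z'\otimes I$, so that $\sum_{i,j}e_{ji}^{(2)}be_{ij}^{(1)}c=b\Sigma c$. Thus
$$\frac1N\sum_{i,j}e_{ji}^{(2)}D_{ij}d=d+R,\qquad\|R\|\leq K/N .$$
The identity $\frac1N\sum_{i,j}\E D_{ij}\tr(e_{ji}^{(2)}d\,T^{2p-1})=0$ now reads
\begin{equation}\label{sd}
\begin{split}
\E\tr(dT^{2p-1})={}&-\E\tr(RT^{2p-1})\\
&-\sum_{k+k'=2p-2}\E\,\frac1N\sum_{i,j}\tr\big(e_{ji}^{(2)}d\,T^k(D_{ij}T)T^{k'}\big).
\end{split}
\end{equation}
The first term on the right has modulus at most $Kx^{2p-1}/N=o(1)\,x^{2p-2}$. For each $k$, the summand in the second is the expectation of two terms of type $J_2(k)$ and at most $K$ terms of type $J_1(k)$.

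By Lemma \ref{small} and the bounds $\delta\leq1$, $\|T\|\leq2n$ and $x\geq1$,
$$2\,\E\big(\sqrt\delta\,\tr T^{2p-2}\big)\leq\eta\,x^{2p-2},\qquad\text{where }\ \eta=4\cdot2^{-h}+2e^{-\sqrt N}(2n)^{2p}.$$
Our choice of $h$ and $p$ ensures that $p\eta\to0$. As $a\leq x/2$, Lemma \ref{terms}(i) yields
\begin{equation}\label{J}
\E|J_s(k)|\leq(2^{-k}+2^{-k'}+\eta)\,x^{2p-2}.
\end{equation}
Summing over $k$, the terms of type $J_2$ contribute at most $2(4+2p\eta)x^{2p-2}$ to \eqref{sd}. For the terms of type $J_1$ we use Lemma \ref{terms}(ii) when $\min(k,k')\leq h$, and \eqref{J} otherwise. They contribute at most
$$K\Big(\frac{2p(2n)^h}N+2\cdot2^{-h}+2p\eta\Big)x^{2p-2}=o(1)\,x^{2p-2}.$$
Consequently $|\E\tr((y_l\otimes U_l)T^{2p-1})|\leq(8+o(1))x^{2p-2}$ for each $l$, and
$$x^{2p}=2\operatorname{Re}\sum_{l=1}^n\E\tr\big((y_l\otimes U_l)T^{2p-1}\big)\leq(16n+o(1))\,x^{2p-2}.$$
For large $N$ this contradicts $x^2\geq4a^2=64n$, and the claim is proved.

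Thus $x<8\sqrt n$ for large $N$. Since $\|T\|^{2p}\leq2rN^2\tr T^{2p}$, Markov's inequality gives
$$\Prob(\|T\|>9\sqrt n)\leq2rN^2(8/9)^{2p}\longrightarrow0 .\qedhere$$
\end{proof}

\noindent{\bf Note:} By \eqref{large}, the theorem is false with $F_l(\overline{\U})$ in place of $F_l(\U)$. The proof sees the difference in the flip. Differentiating $\overline U_l$ produces $e_{ji}$ instead of $e_{ij}$, so the unitary $\Sigma$ is replaced by its partial transpose, which has norm $N$.

\section{Transposition and Operator Space Structures}\label{choice}

We now choose the test matrices. Let $\F^1,\F^2,\ldots$ be a list of all finite tuples of contractive polynomials whose coefficients have a common size and entries in $\mathbb Q+i\mathbb Q$. For $\F=(F_1,\ldots,F_n)$ and sequences of unitaries $\V$ and $\W$, put
$$\rho(\F;\V,\W)=\frac1{\sqrt n}\Big\|\sum_{l=1}^nF_l(\V)\otimes W_l\Big\|.$$

\begin{prop}\label{select}
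The sequences $\U^k$ can be chosen so that, whenever $k\geq i$,
\begin{enumerate}
\item[(i)] $\rho(\F^i;\U^k,\U^k)\leq9$;
\item[(ii)] $\rho(\F^i;\U^j,\U^k)<3$ and $\rho(\F^i;\overline{\U}{}^j,\U^k)<3$ for every $j\neq k$.
\end{enumerate}
\end{prop}

\begin{proof}
List the elements of $\mathbb C[G]$ with coefficients in $\mathbb Q+i\mathbb Q$ as $f_1,f_2,\ldots$. By \eqref{cm} and Theorem \ref{key}, for each $m$ some value $\W^m$ of a Haar sequence of large size satisfies
$$\big|\,\|f_i(\W^m)\|-\|f_i(\lambda)\|\,\big|<1/m,\qquad\rho(\F^i;\W^m,\W^m)\leq9\qquad(i\leq m).$$
Then $\W^m$ and $\overline{\W}{}^m$ converge strongly. Lemmas \ref{strong} and \ref{free} have two consequences for each tuple $\F$ in the list.

(a) If $\V$ is a fixed sequence of unitary matrices, or if $\V=\lambda$, then
$$\limsup_m\rho(\F;\V,\W^m)\leq\rho(\F;\V,\lambda)\leq2.$$

(b) If $\V$ is a fixed sequence of unitary matrices, then
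$$\limsup_m\rho(\F;\W^m,\V)\leq\rho(\F;\lambda,\V),$$
and the same holds with $\overline{\W}{}^m$ in place of $\W^m$.

We choose $\U^k=\W^{m_k}$ inductively, with $m_k\geq k$, so that (i) holds. By (a), if $m_k$ is large enough, then
\begin{equation}\label{earlier}
\rho(\F^i;\V,\U^k)<3\quad\text{for }i\leq k\text{ and }\V\in\{\lambda\}\cup\{\U^j,\overline{\U}{}^j:j<k\}.
\end{equation}
At each earlier stage $j<k$ we have arranged that $\rho(\F^i;\lambda,\U^j)<3$ for $i\leq j$. By (b), if $m_k$ is large enough, we also have
\begin{equation}\label{later}
\rho(\F^i;\U^k,\U^j)<3,\quad\rho(\F^i;\overline{\U}{}^k,\U^j)<3\quad\text{for }i\leq j<k .
\end{equation}
Statement (ii) follows from \eqref{earlier} when $j<k$, and from \eqref{later}, with $j$ and $k$ interchanged, when $j>k$.
\end{proof}

We fix this choice for the rest of the paper.

\begin{thm}\label{tame}
Let $\Lambda$ and $\Lambda'$ be infinite subsets of $\mathbb N$.
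\begin{enumerate}
\item[(i)] The algebra $\cA_{\Lambda'}$ is tame along $\Lambda$.
\item[(ii)] If $\Lambda\cap\Lambda'=\emptyset$, then $\cA_{\Lambda'}\tp$ is tame along $\Lambda$.
\end{enumerate}
In particular, $\cA_\Lambda$ is not completely isomorphic to $\cA_\Lambda\tp$.
\end{thm}

\begin{proof}
Let $\mathbf u=(u_l)$ be the generating sequence of $\cA_{\Lambda'}$. The $*$-homomorphism $g_l\mapsto u_l$ maps the open unit ball of $\M_r\otimes C^*(G)$ onto that of $\M_r(\cA_{\Lambda'})$. So every $n$-tuple of contractions in $\M_r(\cA_{\Lambda'})$ is a limit of tuples $(F_1(\mathbf u),\ldots,F_n(\mathbf u))$, with $(F_1,\ldots,F_n)=\F^i$ for some $i$. For such a tuple and $k\geq i$, Proposition \ref{select} gives
$$\Big\|\sum_{l=1}^nF_l(\mathbf u)\otimes U_l^k\Big\|=\sqrt n\,\sup_{j\in\Lambda'}\rho(\F^i;\U^j,\U^k)\leq9\sqrt n .$$
This proves (i). For (ii), repeat the argument with $\overline{\mathbf u}$ and $\overline{\U}{}^j$, noting that $j\neq k$ when $j\in\Lambda'$ and $k\in\Lambda$. The last assertion follows from (i) and Proposition \ref{obstruct}.
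\end{proof}

\section{Simple Algebras}

Let $\cA=\cA_{\mathbb N}$, and let $\pi_k:\cA\to\M_{N_k}$ be the coordinate representations. They separate the points of $\cA$. We embed $\cA$ in a simple algebra by the method of Dadarlat \cite{Da}.

Choose a sequence $(k_j)$ in which every positive integer occurs infinitely often. Put $r_1=1$ and $r_{j+1}=r_j(1+N_{k_j})$. Define unital injective $*$-homomorphisms
$$\psi_j:\M_{r_j}(\cA)\to\M_{r_{j+1}}(\cA),\qquad\psi_j(x)=\begin{pmatrix}x&0\\0&({\rm id}\otimes\pi_{k_j})(x)\otimes1_{\cA}\end{pmatrix}.$$
Let $\cB$ be the inductive limit. It is separable and unital, and it contains $\cA$.

\begin{lem}\label{simple}
The algebra $\cB$ is simple and has a unique tracial state.
\end{lem}

\begin{proof}
A non-zero closed ideal contains a non-zero element $x$ of some $\M_{r_j}(\cA)$. Choose $k$ with $({\rm id}\otimes\pi_k)(x)\neq0$, and then $i\geq j$ with $k_i=k$. The image of $x$ in $\M_{r_{i+1}}(\cA)$ has a non-zero scalar matrix as a diagonal block. The ideal therefore contains $1$.

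Every stage has a tracial state, so $\cB$ has one by compactness. A tracial state of $\cB$ restricts on $\M_{r_j}(\cA)$ to $\tr\otimes\tau_j$, where the $\tau_j$ are tracial states of $\cA$ and
$$(1+N_{k_j})\,\tau_j=\tau_{j+1}+N_{k_j}\tr\circ\,\pi_{k_j}.$$
For two tracial states of $\cB$ this gives $\|\tau_j-\tau_j'\|\leq\frac12\|\tau_{j+1}-\tau_{j+1}'\|$ for every $j$. These norms are bounded by $2$, so they all vanish.
\end{proof}

\begin{thm}\label{main}
Let $\cC$ be a non-zero exact $C^*$-algebra.
\begin{enumerate}
\item[(i)] No completely bounded map takes a closed subspace of $\cB\otimes\cC$ onto $\cB\tp$, or onto $(\cB\otimes\cC)\tp$. In particular, neither $\cB$ nor $\cB\otimes\cC$ is completely isomorphic to its opposite.
\item[(ii)] Let $E_n=\operatorname{span}\{u_1^*,\ldots,u_n^*\}\subseteq\cB$. Every linear isomorphism $v$ of $E_n\tp$ onto a subspace of $\cB\otimes\cC$ satisfies
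$$\|v\|\,\|v^{-1}\|_{cb}\geq\sqrt n/9 .$$
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{tame} and Lemma \ref{perm}, the algebras $\M_{r_j}(\cA)$ are tame along $\mathbb N$. By the same lemma, so are $\cB$, $\cB\otimes\cC$, and all closed subspaces of $\cB\otimes\cC$. Both $\cB\tp$ and $(\cB\otimes\cC)\tp$ contain $\cA\tp$ completely isometrically. Hence (i) follows from Proposition \ref{obstruct}(ii). For (ii), apply Proposition \ref{obstruct}(i) with $q=v^{-1}$ and $y_l=v(\overline u_l)$.
\end{proof}

The order $\sqrt n$ in (ii) cannot be improved. Pisier \cite{P1} proved that every $n$-dimensional operator space embeds in the compact operators with $\|v\|_{cb}\|v^{-1}\|_{cb}\leq\sqrt n+\varepsilon$.

\begin{cor}\label{cor}
\begin{enumerate}
\item[(i)] There is a separable unital purely infinite simple $C^*$-algebra which is not completely isomorphic, and so not $*$-isomorphic, to its opposite.
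\item[(ii)] There is an operator $S$ such that $C^*(S)$ is not completely isomorphic to $C^*(S\tp)$.
\item[(iii)] The algebra $\cB$ is not completely isomorphic to any group or groupoid $C^*$-algebra.
\end{enumerate}
\end{cor}

\begin{proof}
For (i) take $\cB\otimes\mathcal O_2$, which is simple and purely infinite (cf. \cite[Theorem 4.1.10]{Ro}). For (ii) take the tensor product of $\cB$ with a UHF algebra, which is singly generated by \cite{OZ}. For (iii), groupoid $C^*$-algebras are $*$-isomorphic to their opposites \cite{BS}. If $\cB$ were completely isomorphic to one of them, then $\cB\tp$ would be too, and hence $\cB$ would be completely isomorphic to $\cB\tp$.
\end{proof}

\section{A Continuum of Isometric $C^*$-algebras}

For a simple algebra, transposition is the only freedom that Kadison's theorem leaves. In a direct sum we may transpose each summand separately. Partition $\mathbb N$ into infinite sets $\Lambda_1,\Lambda_2,\ldots$. For $S\subseteq\mathbb N$, form the $c_0$-direct sum
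$$\cD_S=\bigoplus_{j\in S}\cA_{\Lambda_j}\ \oplus\ \bigoplus_{j\notin S}\cA_{\Lambda_j}\tp .$$

\begin{thm}\label{continuum}
The separable $C^*$-algebras $\cD_S$ are all isometric. If $S\neq S'$, then no completely bounded map takes a closed subspace of $\cD_S$ onto $\cD_{S'}$.
\end{thm}

\begin{proof}
Transposing the appropriate summands gives an isometry of $\cD_S$ onto $\cD_{S'}$.

Suppose that $j\in S\setminus S'$. By Theorem \ref{tame}, every summand of $\cD_S$ is tame along $\Lambda_j$. By Lemma \ref{perm}, so is every closed subspace of $\cD_S$. Since $\cD_{S'}$ contains $\cA_{\Lambda_j}\tp$, Proposition \ref{obstruct} applies. If instead $j\in S'\setminus S$, transpose both algebras. This replaces $S$ and $S'$ by their complements and returns us to the first case.
\end{proof}

\noindent{\bf Note:} Our method has two limitations. By Lemma \ref{perm} every exact $C^*$-algebra is tame, so the algebras constructed here are not exact. By \eqref{large}, no von Neumann algebra containing $\prod_k\M_{N_k}$ is tame. We therefore do not decide whether an exact $C^*$-algebra, or a von Neumann algebra, can fail to be completely isomorphic to its opposite.

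\end{document}
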